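\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Th}{Th}

\title{An algorithm to decide if a group is a 3-manifold group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A 3-manifold group is a group isomorphic to the fundamental group of a 3-manifold. Given a finite presentation and a solution to the word problem, Groves, Manning and Wilton showed how to recognize the groups of closed geometric 3-manifolds. Bering, Qing and Wigglesworth showed how to recognize 3-manifold groups among free-by-cyclic groups. We solve the general problem, with an algorithm that recognizes all 3-manifold groups among all finitely presented groups, given a solution to the word problem. The manifold may be reducible, non-orientable, or have boundary, and the algorithm constructs it when it exists. The proof combines the completeness theorem of first-order logic with geometrization and the Rips theory of actions on real trees.
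\end{abstract}

\maketitle

\section{Introduction}

If a finitely presented group is the fundamental group of a 3-manifold, a naive search will eventually find the manifold. The difficulty is to know when to stop searching. By the Adyan--Rabin theorem this cannot be decided from a presentation alone, since $\Z^4$ embeds in no 3-manifold group. We show that the word problem is the only obstacle.

\begin{introthm}\label{main}
There is an algorithm that takes a finite presentation of a group $G$ and a solution to its word problem, and decides whether $G$ is the fundamental group of a 3-manifold. If it is, the algorithm produces a compact triangulated 3-manifold $M$ and an isomorphism $G\to\pi_1M$.
\end{introthm}

No restriction is placed on the manifold. In particular it may have compressible boundary or contain two-sided projective planes.

\begin{introthm}\label{closed}
With the same input, one can decide whether $G$ is the fundamental group of a closed 3-manifold, and whether it is the fundamental group of a closed orientable 3-manifold.
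\end{introthm}

\subsection*{3-Manifold groups in familiar classes}
In many classes of groups a solution to the word problem can be computed from a presentation. Theorem~\ref{main} then needs no additional input.

\begin{introcor}
There is an algorithm to decide whether a finitely presented group is a 3-manifold group, provided that the group is known to be residually finite, hyperbolic, automatic, or a one-relator group.
\end{introcor}

Free-by-cyclic groups are residually finite. By Stallings' fibration theorem, an outer automorphism of a free group is induced by a surface homeomorphism exactly when its mapping torus is a 3-manifold group. So one special case is the decidability of geometricity for outer automorphisms, proved in \cite{BQW}. Our proof does not use that result.

\subsection*{History}
Bestvina and Handel decided geometricity for irreducible outer automorphisms using train tracks \cite{BH}. Bering, Qing and Wigglesworth treated all outer automorphisms, and deduced that 3-manifold groups can be recognized among free-by-cyclic groups \cite{BQW}. That corollary is our starting point.

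For general groups with a solution to the word problem, Manning recognized closed hyperbolic 3-manifold groups by computing with representation varieties \cite{Man}. Groves and Wilton recognized free groups and limit groups \cite{GW}. Groves, Manning and Wilton extended Manning's theorem to closed manifolds modelled on any of the eight geometries \cite{GMW}. To our knowledge the problem has remained open for closed manifolds with a nontrivial geometric decomposition, and for manifolds with general boundary.

Touikan's work is the closest on the side of splittings \cite{Tou}. In groups without 2-torsion he detects free splittings, and lists up to automorphism the acylindrical splittings dual to tracks in a given complex. We use his result on free splittings. Dahmani and Groves search in parallel for a splitting and for a proof of compactness \cite{DGr}, and we borrow that idea. Our limiting arguments adapt those of Bestvina \cite{Bes}, Paulin \cite{Pau} and Sela \cite{Sel}.

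\subsection*{Key tools and technical advances}
We must find a finite refutation whenever $G$ is not a 3-manifold group. A finite part of the multiplication table will not do, since every finite subset of $\Z^4*\Z$ maps injectively to a free group under some homomorphism.

\subsubsection*{Refutations from first-order logic}
For one-ended $G$ we write down an infinite, recursively enumerable list of first-order axioms about an action of $G$ on a tree. If $G$ is a 3-manifold group, they hold for the tree dual to the characteristic annuli and tori. Our main result, Theorem~\ref{consistent}, is the converse: any model of the axioms yields a 3-manifold. If there is no manifold, the completeness theorem therefore supplies a finite contradiction.

\subsubsection*{Splittings as axioms}
A model could have infinitely long translations, or vertex groups that are only degenerate limits of Kleinian groups. Rips theory converts either degeneration into a splitting of $G$. Splittings can be enumerated, and the way they meet the characteristic tree of a 3-manifold is known. We add this knowledge to the axioms, and it excludes both degenerations.

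\subsubsection*{Morphisms that cannot fold}
To test whether a Seifert piece or an $I$-bundle has room on its boundary for all its neighbours, we must know that piece exactly. Proposition~\ref{nofold} shows that a suitable map to the characteristic tree is automatically an isomorphism. This turns the test into one more family of axioms.

The method gives no useful bound on running time.

\subsection*{Organization of the paper}
Section~\ref{prelim} collects the results we quote and explains how splittings are enumerated. Section~\ref{tree} translates between manifolds and trees. Section~\ref{bound} bounds the action on the characteristic tree, and Section~\ref{vertex} treats the vertex groups. The algorithm for one-ended groups is in Section~\ref{oneended}, and the general algorithm is in Section~\ref{general}. Section~\ref{examples} contains two examples.

\section{Preliminaries}\label{prelim}

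We use standard 3-manifold topology, including geometrization, as presented in \cite{Hem,AFW}. A finitely generated 3-manifold group is the fundamental group of a compact 3-manifold \cite{Sco}. Enumerating triangulations and Tietze transformations therefore gives a procedure \textsc{FindManifold}, which halts exactly when its input is a 3-manifold group, and then returns a manifold and an isomorphism.

\subsection{Characters}
Write $G^2$ for the subgroup generated by all squares in $G$. It has finite index when $G$ is finitely generated. Given a homomorphism $w\colon G\to\{\pm1\}$ and a subgroup $H$, put $H^+=H\cap\ker w$. We call $w$ \emph{tame} if $G^+$ is torsion-free and no involution of $G$ commutes with a nontrivial element of $G^+$. In that case finite subgroups and centralizers of involutions have order at most two. If $w$ is not tame, a search using the word problem finds a witness.

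A \emph{point reflection} is an involution of a 3-manifold that has a fixed point and is modelled on $-\mathrm{id}$ near each of its fixed points.

A group is \emph{CSA} if its maximal abelian subgroups are malnormal. Failure of this property is witnessed by finitely many elements. Solvable subgroups of CSA groups are abelian, and torsion-free discrete subgroups of $\mathrm{PSL}_2(\mathbb C)$ are CSA.

\subsection{Known algorithms}
We use the following results.
\begin{enumerate}
\item[(Q1)] If a recursively enumerable set of first-order sentences has no model, a search through proofs finds a finite inconsistent subset. This is G\"odel's completeness theorem.
\item[(Q2)] The first-order theory of the real field is decidable. The number of components of a semialgebraic set defined over $\mathbb Q$ is computable \cite{BPR}.
\item[(Q3)] Given a finite presentation and a solution to the word problem, one can decide whether a group is the fundamental group of a closed geometric 3-manifold \cite{GMW}. If the group has no 2-torsion, one can decide whether it is a nontrivial free product \cite{Tou}.
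\item[(Q4)] Solvability of finite systems of equations with rational constraints in a free group is decidable \cite{DGH}.
\item[(Q5)] Given two hyperbolic groups, each with a finite list of finite tuples, one can decide whether some isomorphism takes each tuple to a conjugate of the corresponding tuple. One can also compute generators for the group of automorphisms preserving each tuple up to conjugacy \cite{DG11}.
\item[(Q6)] Given a finite presentation, a solution to the word problem, and finitely many finitely generated subgroups, there is a procedure that halts exactly when the group is hyperbolic relative to those subgroups \cite{DG13}.
\end{enumerate}

\subsection{Splittings}
Actions on simplicial trees may invert edges, and $G_e$ denotes the pointwise stabilizer of an edge $e$. We subdivide inverted edges when recording an action as a graph of groups. A \emph{morphism} is an equivariant map that takes vertices to vertices and edges to edges. The \emph{star} of a vertex is the set of edges at that vertex. A splitting is \emph{relative} to given subgroups if each of them fixes a vertex.

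\begin{lemma}[{\cite{Dun}; see also \cite{GL}}]\label{resolution}
Let a finitely presented group $H$ act on a tree $T$ with virtually abelian edge stabilizers, relative to finitely many finitely generated subgroups. Then there is a morphism $T_1\to T$ from a cocompact $H$-tree, relative to the same subgroups, with finitely generated edge stabilizers. In any cocompact $H$-tree with finitely generated virtually abelian edge stabilizers, the vertex stabilizers are finitely presented.
\end{lemma}

By an \emph{abelian splitting} we mean a nontrivial amalgam or an HNN extension over a finitely generated abelian group, possibly trivial.

\begin{lemma}\label{enumerate}
Given a finitely presented group $H$, a solution to its word problem, and finitely many finitely generated subgroups, one can enumerate the abelian splittings of $H$ relative to those subgroups. Each splitting is specified by generators for its vertex and edge groups.
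\end{lemma}

\begin{proof}
Enumerate the presentations of $H$ that have the form of an amalgam or HNN extension, without requiring the edge maps to be injective. Replacing the vertex and edge groups by their images in $H$ gives a true graph of groups decomposition of $H$. Every abelian splitting occurs, by Lemma~\ref{resolution}. The word problem decides whether the edge group is abelian, and a search finds conjugators that move the given subgroups into vertex groups.

For an amalgam $A*_CB$ we must also confirm that $A\ne C\ne B$. If $A$ is nonabelian, the word problem shows this, and then $A\neq C$. If $A$ is abelian and $A\ne C$, then $H$ maps onto $A/C$ by killing $B$. So a search finds a finite quotient of $H$ in which $A$ and $C$ have different images. The same applies to $B$.
\end{proof}

We will also need splittings for which presentations of the vertex groups are known.

\begin{lemma}\label{listed}
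Given a finite presentation of $G$ and a homomorphism $w\colon G\to\{\pm1\}$, one can enumerate a family of cocompact $G$-trees, together with finite presentations of their stabilizers, in which every $G_e^+$ is finitely generated free abelian. The family includes every such tree whose vertex stabilizers are linear in characteristic zero.
\end{lemma}

\begin{proof}
Enumerate presentations of $G$ having the form of a finite graph of finitely presented groups, in which the kernel of $w$ on each edge group is identified with some $\Z^r$. We must confirm that the edge maps are injective, and it suffices to do so on these subgroups $\Z^r$. For each edge map, search for a representation of the target vertex group over a number field that is injective on $\Z^r$. Injectivity is decidable, because the lattice of relations among commuting matrices over a number field is computable \cite{BBCIL}.

A finitely generated linear group in characteristic zero lies in $\GL_n(R)$ for a finitely generated domain $R$. For any finitely generated abelian subgroup, some specialization of $R$ to a number field is injective on that subgroup \cite{GS}. So the search succeeds when the vertex groups are linear.
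\end{proof}

We call the trees in this family \emph{listed}.

\subsection{Actions on real trees}
An action on an $\R$-tree is \emph{nontrivial} if it has no global fixed point. An arc is \emph{stable} if all its nondegenerate subarcs have the same pointwise stabilizer. An action is stable if every arc contains a stable arc.

\begin{theorem}[{\cite[Theorem 5.1]{Gui}}]\label{guirardel}
Let a finitely generated, torsion-free, one-ended group act minimally and nontrivially on an $\R$-tree. Suppose that tripod stabilizers are trivial and that every arc with nontrivial stabilizer is stable. Then the tree decomposes as a graph of actions in which each vertex action is one of the following: simplicial; dual to an arational measured foliation on a compact surface; or an action on a line with dense orbits, through a finitely generated group of isometries.
\end{theorem}

A subtree $Z$ is \emph{indecomposable} if, for all arcs $I,J\subset Z$, the arc $J$ is covered by a finite chain of translates of $I$ under the stabilizer of $Z$, with consecutive translates sharing an arc.

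\begin{theorem}[{\cite{LP} and \cite[Proposition 1.25]{Gui}}]\label{geometric}
Let a finitely presented group $H$ act nontrivially on an $\R$-tree $Y$, and let $C_1,\dots,C_m$ be finitely generated subgroups that each fix a point. Then $H$ has a nontrivial action on an $\R$-tree $Y'$ in which each $C_j$ fixes a point and each arc stabilizer fixes an arc of $Y$. Moreover $Y'$ is a graph of actions whose nondegenerate vertex trees are indecomposable, or are arcs with no interior branch points.
\end{theorem}

\begin{theorem}[{\cite[Theorems 9.5 and 9.6]{BF}}]\label{rips}
Let a finitely presented group $H$ have a nontrivial, minimal, stable action on an $\R$-tree that is not a line. Let $C_1,\dots,C_m$ be finitely generated subgroups that each fix a point. Then $H$ splits nontrivially, relative to the $C_j$, over a group that is $E$-by-cyclic for some subgroup $E$ fixing an arc.
\end{theorem}

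\section{The characteristic tree}\label{tree}

We first isolate the algebraic features of the decomposition of a 3-manifold along annuli and tori. We then show that these features are enough to rebuild a manifold.

\subsection{Defining the trees}
A $G$-tree is \emph{labelled} if its vertices are divided invariantly into \emph{rigid} and \emph{fibred} ones.

\begin{definition}\label{admissible}
A labelled $G$-tree without leaves is \emph{admissible} for $w$ if the following hold.
\begin{enumerate}
\item Every $G_e^+$ is abelian.
\item An element of $G^+$ that fixes two edges at a vertex $v$ fixes all edges at $v$. We write $K_v$ for the group of such elements.
\item If $v$ is rigid then $K_v=1$. If $v$ and $v'$ are adjacent then $K_v\cap K_{v'}=1$.
\item For $g\in G_v$ and $k\in K_v$ we have $gkg^{-1}=k^{\pm1}$. For each edge $e$ at $v$, the group $G_e^+/K_v$ is torsion-free.
\end{enumerate}
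If the tree is a single vertex $v$, we let $K_v$ be the group of elements of $G^+$ that have finitely many conjugates.
\end{definition}

In an admissible tree, the edges fixed by a nontrivial element of $K_v$ are exactly those at $v$. The fixed set of any nontrivial element of $G^+$ has diameter at most two.

\begin{definition}
A vertex $v$ is \emph{Kleinian} if $G_v$ has a discrete faithful representation in $\Isom(\HH^3)$ with orientation character $w$, in which involutions are point reflections and $G_e^+$ is unipotent for each edge $e$ at $v$.
\end{definition}

Reflector curves of a 2-orbifold are not counted as part of its boundary.

\begin{definition}\label{planar}
Let $e_1,\dots,e_m$ represent the $G_v$-orbits of edges at $v$. The vertex $v$ is \emph{planar} if there are a compact 2-orbifold $O$ with nonempty boundary, disjoint compact connected 1-suborbifolds $a_1,\dots,a_m\subset\partial O$, and an isomorphism $G_v/K_v\to\pi_1O$ taking each $G_{e_j}/K_v$ to a conjugate of $\pi_1a_j$, such that one of the following holds:
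\begin{itemize}
\item $K_v=1$ and $O$ has no reflectors;
\item $K_v\cong\Z$, and $w|_{G_v}$ is the product of the orientation character of $O$ and the sign of the conjugation action on $K_v$.
\end{itemize}
\end{definition}

Call a one-ended group $G$ \emph{exceptional} if $G^2$ is the fundamental group of a closed surface or of a closed geometric 3-manifold.

\subsection{From manifolds to trees}

\begin{proposition}\label{characteristic}
Let $N$ be a compact 3-manifold with one-ended fundamental group $G$ and orientation character $w$. Then $w$ is tame, and the conjugacy classes of involutions correspond bijectively to the projective planes in $\partial N$. If $G$ is not exceptional, it has a minimal admissible tree $T_0$ with the following properties.
\begin{enumerate}
\item Every vertex group embeds in $\GL_5(\R)$. Rigid vertices are Kleinian and fibred vertices are planar.
\item If $v$ is fibred, then $G_v^+/K_v$ is a free product of cyclic groups. If also $K_v=1$, then $G_v^+$ is the group of a compact surface whose boundary subgroups are exactly the groups $G_e^+$ for edges $e$ at $v$.
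\item In every $G^+$-tree with abelian edge stabilizers, the groups $G_e^+$ for edges $e$ of $T_0$, and $G_v^+$ for rigid vertices $v$ of $T_0$, have bounded orbits.
\item The edge group of every abelian splitting of $G^+$ has bounded orbits in $T_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Cone off the spheres and projective planes in $\partial N$, and let $X$ be the universal cover of the resulting orbifold. Then $M=X/G^+$ is a compact orientable manifold with one-ended group and no boundary spheres. So $M$ is irreducible and aspherical, with incompressible boundary. In particular $G^+$ is torsion-free. Fixed points in $X$ are isolated, so by Smith theory each involution fixes exactly one point. This proves the first assertion.

Suppose that $G$ is not exceptional. Let $D$ be the double of $M$, with $D=M$ if $M$ is closed. The group generated by $G$ and the reflections in the components of $\partial X$ acts on $\widetilde D\supset X$, and $G$ is the stabilizer of $X$. By geometrization in its equivariant form \cite{MS,DL}, this group preserves a family of planes covering the tori and Klein bottles of the geometric decomposition of $D$, and it acts isometrically on the geometric pieces.

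Each piece is modelled on $\HH^3$ or $\HH^2\times\R$. This needs comment only when $D$ is itself geometric. In that case $\partial M\ne\emptyset$, and the reflection excludes $\widetilde{\mathrm{SL}}_2$. The group $\pi_1D$ is not virtually solvable, since $G$ would then be virtually $\Z^2$ and hence exceptional.

Let $T_0$ be the subtree of the dual tree consisting of the pieces that meet the interior of $X$. Label the hyperbolic pieces rigid and the others fibred. The vertex groups embed in $\GL_5(\R)$, and the rigid vertices are Kleinian. Each $G_e^+$ acts by translations on a Euclidean plane, so it is abelian. Edges at a rigid vertex correspond to distinct parabolic points, so their stabilizers in $G^+$ meet trivially.

Now let $v$ be fibred. No plane bounding its piece is a component of $\partial X$, since the reflection would match the fibres on the two sides. The components of $\partial X$ meet the piece in disjoint totally geodesic planes, which must be all vertical or all horizontal. So $X$ meets the piece in $P\times L$. Here $L$ is $\R$ or a compact interval, and $P\subset\HH^2$ is a region bounded by complete geodesics, with its cusps truncated. The edges at $v$ correspond to the cusps of $P$. If there is a cusp, there are at least three.

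An element of $G_v^+$ cannot act on $P$ as a reflection, since it would also reverse $L$ and so have order two. It follows that $K_v$ is the kernel of the action on $P$. This kernel is infinite cyclic if $L=\R$, and trivial otherwise. Take $O=P/G_v$, and let the $a_j$ be the images of the truncating horocycles. The boundary of $O$ is nonempty because $G$ is not exceptional. If $L$ is an interval, then $O$ has no reflectors, because fixed points in $X$ are isolated. This proves (1) and (2).

Adjacent Seifert pieces have different fibres. Together with the description above, this shows that $T_0$ satisfies the conditions of Definition~\ref{admissible}. Rigid vertex groups are non-elementary, so $T_0$ has no leaves. Being cocompact, it is minimal.

Finally let $S$ be a $G^+$-tree with abelian edge stabilizers, subdivided to remove inversions. By transversality there is a system of disjoint essential annuli and tori in $M$ whose dual tree maps equivariantly to $S$. Doubling gives a system of incompressible tori in $D$. These tori can be isotoped off the hyperbolic pieces and off the surfaces of the geometric decomposition. So the groups in (3) have bounded orbits in the tree dual to the doubled system. They therefore have bounded orbits in its $G^+$-invariant subtree dual to the original system, and in $S$. This proves (3).

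If $S$ is an abelian splitting, its edge group $C$ contains the group of one of the annuli or tori. So some nontrivial $c\in C$ fixes a point of $T_0$. The fixed set of $c$ is bounded and $C$-invariant, which proves (4).
\end{proof}

\subsection{From trees to manifolds}

\begin{proposition}\label{gluing}
Let $w$ be tame, and let $T$ be a cocompact admissible $G$-tree in which every $G_e^+$ is nontrivial. If all rigid vertices are Kleinian and all fibred vertices are planar, then $G$ is a 3-manifold group.
\end{proposition}

\begin{proof}
For each vertex $v$ we construct a proper action of $G_v$ on a simply connected 3-manifold. It will have orientation character $w$, its involutions will be point reflections, and its boundary will consist of planes indexed equivariantly by the edges at $v$.

Let $v$ be rigid, and let $Q\le G_v$ be the stabilizer of the parabolic point fixed by $G_e^+$. Then $Q^+$ is abelian and contains $G_e^+$. A nontrivial element of $G_e^+$ fixes no other edge at $v$, so $Q^+$ fixes $e$. Hence $Q^+=G_e^+$ and $Q=G_e$. For the same reason distinct edges give distinct parabolic points. Remove an invariant family of small disjoint open horoballs at these points from $\HH^3$.

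Let $v$ be fibred, with orbifold $O$. We let $G_v$ act diagonally on $\widetilde O\times\R$. If $K_v=1$, it acts on $\R$ by the signs that make the orientation character equal to $w$. An involution then rotates $\widetilde O$ and reverses $\R$. If $K_v\cong\Z$, the second cohomology of the virtually free group $\pi_1O$ vanishes with twisted real coefficients. So the translation action of $K_v$ on $\R$ extends to an isometric action of $G_v$. The orientation character of the diagonal action is $w$. By tameness an involution inverts $K_v$, so again it reverses $\R$ and rotates $\widetilde O$. In both cases, delete all of the boundary except the interiors of the sets $\widetilde a_j\times\R$ and their translates.

Now delete the isolated fixed points and take quotients. This gives manifolds with fundamental groups $G_v$. Their boundary components are open annuli, open M\"obius bands, tori and Klein bottles. The two surfaces belonging to an edge $e$ have the same group $G_e$ and the same orientation character. So the identity of $G_e$ is induced by a homeomorphism between them.

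If $e$ is inverted, let $E$ be its setwise stabilizer. It is virtually $\Z$ or $\Z^2$, and by tameness its involutions have finite centralizers. So $E$ acts discretely and faithfully on the Euclidean plane, with involutions acting as rotations. If $E$ is virtually cyclic, it is $\Z$ or infinite dihedral. Then $w$ is trivial on the torsion-free index two subgroup $G_e$, and we choose the action to preserve orientation. Let $E$ act on $\R^2\times[-1,1]$, with $E\setminus G_e$ reversing the interval. After deleting fixed points, the quotient has group $E$, and its boundary is the surface belonging to $e$.

Glue all these manifolds according to the quotient graph of groups. By van Kampen's theorem the result has fundamental group $G$.
\end{proof}

\begin{lemma}\label{exceptional}
An exceptional group that has a tame character is a 3-manifold group.
\end{lemma}

\begin{proof}
Tameness rules out nontrivial finite normal subgroups. If $G^2$ is a closed surface group, then $G$ acts faithfully, properly and cocompactly on the Euclidean or hyperbolic plane, by the theorems of Bieberbach and Kerckhoff \cite{Ker}. Involutions have finite centralizers, so they are rotations. Take the product with the action on $\R$ given by $w$.

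If $G^2$ is the group of a closed geometric 3-manifold, that manifold is aspherical, and $G$ acts smoothly, properly and cocompactly on $\R^3$. This follows from Mostow rigidity in the hyperbolic case. In the other cases it follows from the Seifert construction \cite{LR}, using \cite{Ker} when the base is hyperbolic. The fixed set of an involution is a $\Z/2$-acyclic manifold on which its finite centralizer acts cocompactly, so it is a point.

In both cases, delete the isolated fixed points and take the quotient.
\end{proof}

\subsection{Morphisms to the characteristic tree}
Call a morphism \emph{nondegenerate} if every nonempty star contains two edges with different images.

\begin{proposition}\label{nofold}
Let $G$ and $T_0$ be as in Proposition~\ref{characteristic}. Let $T$ be an admissible $G$-tree in which every $G_e^+$ is nontrivial. Then every nondegenerate morphism $f\colon T\to T_0$ is an isomorphism.
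\end{proposition}

\begin{proof}
The map $f$ is onto because $T_0$ is minimal. We may assume that $T$ has an edge, and we show that $f$ is locally injective.

First we claim that for every vertex $v_0$ of $T_0$, the group $W=G_{v_0}^+$ has bounded orbits in $T$. For rigid $v_0$ this is Proposition~\ref{characteristic}(3). If $K_{v_0}\ne1$, the same statement shows that some nontrivial $k\in K_{v_0}$ fixes a point of $T$. The fixed set of $k$ is bounded, and it is invariant under $W$ because $W$ normalizes $\langle k\rangle$. In the remaining case $W$ is a surface group whose boundary subgroups have bounded orbits in $T$. If $W$ had unbounded orbits, transversality would give an essential non-peripheral closed curve whose group fixes an edge of $T$. That group would fix $v_0$ and an edge of $T_0$, hence an edge at $v_0$. This contradicts Proposition~\ref{characteristic}(2), and the claim follows.

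Suppose that distinct edges $e=[u,v]$ and $e'=[u,v']$ have the same image. Put $v_0=f(v)=f(v')$. The group $W=G_{v_0}^+$ contains $G_v^+$ and $G_{v'}^+$, and it fixes a point $p$ of $T$. After exchanging $v$ and $v'$ if necessary, the segment $[p,v]$ contains $e$. Thus $G_v^+$ fixes $e$.

Choose an edge $e''$ at $v$ with $f(e'')\ne f(e)$, and a nontrivial $c\in G_{e''}^+$. Then $c$ fixes both $e$ and $e''$, so it lies in $K_v$ and in $K_{v_0}$. The group $W$ normalizes $\langle c\rangle$, so it preserves the star of $v$ and fixes $v$. Hence $G_{v'}^+$ fixes $e'$ and $e$. A nontrivial element of $G^+$ fixing a further edge at $v'$ now fixes a segment of length three. This contradicts admissibility.
\end{proof}

\section{Bounding the action on the characteristic tree}\label{bound}

The next procedure halts whether or not $G$ is a 3-manifold group.

\begin{proposition}\label{displacement}
There is a procedure \textsc{Bound} that takes a finite presentation of a one-ended group $G$, a solution to its word problem, and a tame character $w$, and returns an integer $b$ with the following property. If $(G,w)$ comes from a 3-manifold and $G$ is not exceptional, then some vertex of $T_0$ is moved a distance at most $b$ by every generator of $G$.
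\end{proposition}

\begin{proof}
We use basic facts about $\Lambda$-trees from \cite{Chi}. Consider structures consisting of a divisible ordered abelian group $\Lambda$ with a positive constant $1$, a $\Lambda$-tree $Z$, and an isometric action of $G^+$ on $Z$, such that:
\begin{enumerate}
\item[(i)] no nontrivial element fixes a segment of length greater than $2$;
\item[(ii)] every element of the edge group of an abelian splitting of $G^+$ fixes a point.
\end{enumerate}
Use one function symbol for each element of $G^+$. By the word problem and Lemma~\ref{enumerate}, these structures are the models of a recursively enumerable first-order theory. When $T_0$ exists, it is a model with $\Lambda=\R$.

We will use the following observation. If $\sigma$ bounds the translation lengths of all $s$ and $st$, for $s,t$ in a finite set of isometries, then some point is moved at most $2\sigma$ by every $s$. Indeed, the axes or fixed sets of these isometries are pairwise within distance $\sigma/2$, so their $\sigma/2$-neighbourhoods have a common point.

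\emph{Claim. In every model, each element has translation length at most some integer.}

Suppose not. Let $\sigma$ be the largest translation length of a generator of $G^+$ or of a product of two generators. By the observation, $\sigma$ exceeds every integer. Choose a base point as in the observation, and keep only the points within an integer multiple of $\sigma$ from it. Identify points whose distance is infinitesimal relative to $\sigma$, extend scalars to $\R$, and pass to the minimal subtree. This gives a nontrivial action of $G^+$ on an $\R$-tree $Y$.

Suppose that $g\ne1$ fixes an arc of $Y$. By (i), $g$ is hyperbolic in $Z$. Its translation length is infinitesimal relative to $\sigma$, and the image of its axis contains the arc. In particular, tripod stabilizers in $Y$ are trivial. If two elements fix a common arc of $Y$, their commutator fixes a segment of $Z$ longer than $2$, so they commute. Commuting hyperbolic elements have the same axis. Hence every arc of $Y$ with nontrivial stabilizer is stable, and Theorem~\ref{guirardel} applies.

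Choose a nondegenerate vertex action. In each case we find a nontrivial splitting of $G^+$ over an abelian group whose nontrivial elements are all hyperbolic in $Z$.

If the action is simplicial, split over the stabilizer of one of its edges. If it is dual to an arational foliation, split along an essential two-sided non-peripheral simple closed curve. Such a curve is hyperbolic in $Y$, and therefore in $Z$.

Suppose it is an action of a group $A$ on a line. If $g\in A$ reverses the line, then $g^2$ fixes it. Since $g^2\ne1$, both $g^2$ and $g$ would translate along an axis in $Z$ whose image contains the line, which is impossible. So $A$ acts by translations. The commutator argument above shows that $A$ is abelian, and its nontrivial elements are hyperbolic in $Z$. Choose an epimorphism $A\to\Z$ that factors through the image of $A$ in $\R$. Its kernel contains all point stabilizers of $A$. So the HNN splitting of $A$ over this kernel extends to $G^+$.

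By Lemma~\ref{resolution}, $G^+$ has an abelian splitting over a finitely generated subgroup of the group just found. That subgroup is nontrivial because $G^+$ is one-ended. This contradicts (ii) and proves the claim.

For $g\in G^+$, add the sentences ``$g$ moves every point further than $n$'' for all integers $n$. The result is inconsistent, so (Q1) computes a bound for the translation length of $g$ that is valid in every model. Apply this to the squares of the generators of $G$ and the squares of their pairwise products. The observation then gives $b$.
\end{proof}

\section{Testing vertex groups}\label{vertex}

\subsection{Rigid vertices}
Fix a Margulis constant $\mu>0$ for $\HH^3$ with $\cosh\mu$ rational. Let $S\subset G$ be finite, and let $S_0\subset S\cap G^+$. We call $(S,S_0)$ \emph{feasible} if there is a map $\rho\colon S\to\Isom(\HH^3)$ such that:
\begin{itemize}
\item $\rho(gh)=\rho(g)\rho(h)$ whenever $g,h,gh\in S$;
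\item $\rho(g)$ has orientation sign $w(g)$, is a point reflection if $g$ is an involution, and is unipotent if $g\in S_0$;
\item if $g,h\in S\cap G^+$ do not commute, then every point is moved at least $\mu$ by $\rho(g)$ or by $\rho(h)$.
\end{itemize}
The identity counts as unipotent, so these conditions on $\rho$ are closed. Feasibility is decidable by (Q2) and the word problem.

\begin{lemma}\label{rigid}
Let $w$ be tame, and let $V=G_v$ be a vertex group of a listed tree. Suppose that $V^+$ is nonabelian and CSA. Suppose that $(S,S_0)$ is feasible whenever $S\subset V$ and each element of $S_0$ fixes an edge at $v$. Then either $v$ is Kleinian, or $V^+$ has an abelian splitting relative to the groups $G_e^+$ for edges $e$ at $v$.
\end{lemma}

\begin{proof}
The group $V$ is finitely presented. So there are homomorphisms $\rho_n\colon V\to\Isom(\HH^3)$ such that each feasibility condition holds for all large $n$. Conjugate them so that a base point minimizes the largest displacement of a generator, up to an error of $1$.

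Suppose that these displacements have a bounded subsequence. Then a subsequence of $(\rho_n)$ converges to a representation $\rho$ satisfying all the conditions. If $\rho$ were not discrete and faithful, there would be nontrivial $g_i\in V^+$ with $\rho(g_i)\to1$. For large $i$, the element $g_i$ would commute with $sg_is^{-1}$ for every generator $s$ of $V^+$. The CSA property would then make $V^+$ abelian. So $v$ is Kleinian.

Otherwise, rescaling gives a nontrivial action of $V$, and hence of $V^+$, on an $\R$-tree $Y$ \cite{Bes,Pau}. Unipotent elements are elliptic in the limit, so each of the finitely generated groups $G_e^+$ fixes a point. Suppose that finitely many elements of $V^+$ fix an arc of $Y$. Near the midpoint of an approximating segment in $\HH^3$, their images under $\rho_n$ are asymptotic to screw motions along that segment. Their commutators therefore move the midpoint by distances tending to zero, and so commute with each other. Thus arc stabilizers in $V^+$ are metabelian, hence abelian.

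Replace $Y$ by the tree $Y'$ of Theorem~\ref{geometric}. Its arc stabilizers are abelian, and we claim that it is stable. It suffices to consider an indecomposable vertex tree $Z$ containing an arc $I$ with nontrivial stabilizer. Let $A$ be the maximal abelian subgroup containing this stabilizer. Two translates of $I$ that share an arc have commuting stabilizers, so they determine the same maximal abelian subgroup. By indecomposability, every element preserving $Z$ normalizes $A$, and so lies in $A$. An element fixing an arc of $Z$ preserves $Z$. Since $A$ is abelian, it also fixes all translates of that arc under the stabilizer of $Z$, and these cover $Z$. So all arcs in $Z$ have the same stabilizer, which proves the claim.

The minimal subtree of $Y'$ is not a line, since $V^+$ is not solvable. Theorem~\ref{rips} gives a relative splitting over a solvable, hence abelian, subgroup. Lemma~\ref{resolution} lets us take that subgroup to be finitely generated.
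\end{proof}

\subsection{Fibred vertices}
Below, $F$ denotes a free group of finite rank.

\begin{lemma}\label{product}
There is an algorithm \textsc{Product?} that takes a finitely presented group $V$ with a solution to its word problem, and accepts or rejects it. Every accepted group is virtually $F$ or $F\times\Z$. The group is accepted if it has a normal subgroup $K$, trivial or infinite cyclic, such that $V/K$ is a free product of cyclic groups.
\end{lemma}

\begin{proof}
Replace $V$ by $V^2$. The last condition is inherited, and $K$ becomes central. If $V$ is abelian, accept exactly when its torsion-free rank is at most two. Suppose that $V$ is nonabelian, with $r$ generators. Use (Q2) to compute the number $n$ of components of the set of homomorphisms $V\to\mathrm{PSL}_2(\R)$ with nonabelian image.

Assume for the moment that $K$ exists. Then $V/K$ has at least two free factors. Centralizers of nontrivial elements of $\mathrm{PSL}_2(\R)$ are abelian, so every homomorphism in our set kills $K$. If $x$ generates a free factor $\Z/p$, the square of the trace of its image takes finitely many values on the set, and so is constant on components. It takes at least $(p-1)/2$ values, because $x$ can be sent to any nontrivial rotation of order dividing $p$. Hence $p\le2n+1$. The kernel of the map from $V/K$ to the product of its finite factors is free. So $V$ has a subgroup of index at most $(2n+1)^r$ that is isomorphic to $F_k$ or $F_k\times\Z$, with $k\ge2$.

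We therefore test each subgroup $U$ of at most this index for being of one of these two forms. In either form, $k$ is determined by $H_1(U)$. Use (Q4) to decide whether some homomorphism $U\to F_k$ is onto on first homology mod $2$, and find one if so. If $U$ has the desired form, this homomorphism has nonabelian image and kills the centre. Its image is then free of rank exactly $k$. Computing a basis of the image gives an epimorphism $U\to F_k$. For the second form, add a homomorphism to $\Z$ so that the map to $F_k\times\Z$ is an isomorphism on first homology. The image contains the commutator subgroup, so this map is onto. If any of these steps fails, $U$ does not have the form in question.

The target is Hopfian, so $U$ is isomorphic to it exactly when our epimorphism is injective. Choose preimages of the generators of the target. The word problem in $U$ decides whether they define an inverse homomorphism. Accept if they do for some $U$.
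\end{proof}

\begin{lemma}\label{planartest}
Let $v$ be a vertex of a listed admissible tree. Given generators for $K_v$, and given that $G_v/K_v$ is virtually free, one can decide whether $v$ is planar.
\end{lemma}

\begin{proof}
First check that $K_v$ is trivial or cyclic, and that each $G_{e_j}/K_v$ is trivial, $\Z/2$, $\Z$ or infinite dihedral. These are computations in virtually abelian groups. Then search for a decomposition of $B=G_v/K_v$ as a graph of finite groups.

If $\pi_1O\cong B$, the conjugacy classes of finite subgroups of $B$ bound the numbers and orders of the cone points and corners of $O$, and the number of components of its reflector locus. The number of generators of $B$ bounds the topology of the underlying surface. So we can list finitely many possibilities for $(O,a_1,\dots,a_m)$. For each one there are finitely many isomorphisms $G_{e_j}/K_v\to\pi_1a_j$, up to inner automorphisms.

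For each choice, (Q5) decides whether there is an isomorphism $B\to\pi_1O$ inducing the chosen maps up to conjugacy. It also gives generators for the automorphisms of $B$ by which two such isomorphisms can differ. The condition on $w$ is decided by computing an orbit of these automorphisms in the finite set $\mathrm{Hom}(B,\{\pm1\})$.
\end{proof}

\subsection{Certifying admissibility}

\begin{definition}\label{certificate}
Let $T$ be a labelled listed tree with at least one edge, in which every $G_e^+$ is nontrivial. A \emph{certificate} for $T$ is an equivariant choice of finitely generated subgroups $L_v\le G_v^+$ such that:
\begin{enumerate}
\item for each edge $e=[v,v']$, the group $L_v$ lies in $G_e^+$ with torsion-free quotient, and $L_v\cap L_{v'}=1$;
\item each generator of $G_v$ centralizes or inverts $L_v$;
\item $L_v=1$ if $v$ is rigid, and $G_v/L_v$ is virtually free if $v$ is fibred;
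\item $G_v^+/L_v$ is hyperbolic relative to a finite family of finitely generated subgroups that includes the nontrivial groups $G_e^+/L_v$, one for each $G_v^+$-orbit of edges at $v$.
\end{enumerate}
\end{definition}

Trees with certificates can be enumerated. Conditions (1) and (2) are confirmed by the word problem and linear algebra in the edge groups. Condition (3) is confirmed by finding a graph of finite groups, and (4) is then confirmed by (Q6).

Peripheral subgroups of a relatively hyperbolic group form an almost malnormal family, and the groups $G_e^+/L_v$ are torsion-free. So a tree with a certificate and no leaves is admissible, with $K_v=L_v$.

\section{Deciding the problem for one-ended groups}\label{oneended}

\subsection{The axioms}

\begin{notation}\label{standing}
Until Section~\ref{algorithm}, $G$ is a finitely presented one-ended group with a solution to its word problem. We assume that $G$ is not exceptional, that $G^2$ is nonabelian, and that $w$ is tame. The integer $b$ is the output of \textsc{Bound}.
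\end{notation}

Our language describes a graph, with a predicate dividing its vertices into rigid and fibred ones, and a function symbol for each element of $G$. The theory $\Th(G,w)$ consists of the following axioms.

\begin{enumerate}
\item[(A1)] The graph has no circuits, and $G$ acts on it preserving labels. Some vertex is joined to its image under each generator by a path of length at most $b$.
\item[(A2)] Conditions (1)--(4) of Definition~\ref{admissible} hold. Here ``$k\in K_v$'' is read as ``$k=1$, or $k\in G^+$ fixes two edges at $v$''.
\item[(A3)] If a finite set $S\subset G$ has no injective map to $\GL_5(\R)$ respecting the products that lie in $S$, then $S$ fixes no vertex.
\item[(A4)] If $v$ is rigid, then $G_v^+$ is CSA. If $(S,S_0)$ is not feasible, then there is no rigid vertex $v$ fixed by $S$ such that each element of $S_0$ fixes an edge at $v$.
\item[(A5)] Let $V$ be a vertex group of a listed tree. If $V^+$ has an abelian splitting relative to the incident groups $G_e^+$, then $V$ fixes no rigid vertex. If \textsc{Product?} rejects $V^+$, then $V$ fixes no fibred vertex.
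\item[(A6)] Let $T$ be a labelled listed tree with a certificate. If some fibred vertex fails the test of Lemma~\ref{planartest}, run with $L_v$ in place of $K_v$, then there is no nondegenerate label-preserving morphism from $T$ to the graph.
\end{enumerate}

We include in (A6) the case where $T$ is a single fibred vertex and \textsc{Product?} accepts $G^+$. By Notation~\ref{standing}, $G$ is then virtually $F\times\Z$ with $F$ nonabelian. The group $K_v$ is infinite cyclic. We find it by searching for a cyclic normal subgroup of $G^+$ whose quotient is virtually free and has no nontrivial finite normal subgroup.

All the axioms are first-order. For (A6), a morphism is determined by the images of finitely many orbit representatives. These images must be fixed by the generators of the vertex groups, and must satisfy finitely many adjacency conditions. Nondegeneracy is witnessed by a pair of edges at each representative, and we write one sentence for each choice of pairs. The theory is recursively enumerable by Sections~\ref{prelim} and~\ref{vertex}.

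\begin{theorem}\label{consistent}
If $G$ is the fundamental group of a 3-manifold with orientation character $w$, then $\Th(G,w)$ has a model. If $\Th(G,w)$ has a model, then $G$ is a 3-manifold group.
\end{theorem}

\begin{proof}
For the first statement we check that $T_0$ is a model. Axiom (A1) is Proposition~\ref{displacement}. Axioms (A2)--(A4) follow from Proposition~\ref{characteristic} and the Margulis lemma. In (A5), a relative splitting of $V^+$ refines the listed tree to a $G^+$-tree with abelian edge stabilizers, on which $V^+$ has unbounded orbits. So $V$ fixes no rigid vertex, by Proposition~\ref{characteristic}(3). The other half of (A5) follows from Proposition~\ref{characteristic}(1) and (2), since the last condition in Lemma~\ref{product} passes to subgroups. If a morphism as in (A6) existed, then $T$ would have no leaves and so be admissible. The morphism would be an isomorphism by Proposition~\ref{nofold}, whereas all fibred vertices of $T_0$ are planar.

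Conversely, take a model. By (A1), some component of the graph is a $G$-invariant tree. Let $T$ be a minimal invariant subtree, which is cocompact because $G$ is finitely generated. It is not a single inverted edge $e$, since $G^2$ would then lie in the abelian group $G_e^+$. So $T$ has no leaves, and it is admissible by (A2). Every $G_e^+$ is nontrivial because $G$ is one-ended. We verify the hypotheses of Proposition~\ref{gluing} in four steps.

\emph{Step 1: Vertex groups of approximations.} Let $T_1\to T$ be any morphism from a cocompact $G$-tree with finitely generated edge stabilizers. Label $T_1$ by pulling back the labels of $T$. By (A3), each vertex group of $T_1$ embeds in $\GL_5$ over an ultrapower of $\R$. So $T_1$ is listed. If $u$ is a fibred vertex of $T_1$, then $G_u$ is virtually $F$ or $F\times\Z$, by (A5). If $u$ is rigid, then $G_u^+$ is abelian or $u$ is Kleinian, by (A4), (A5) and Lemma~\ref{rigid}. In every case, all abelian subgroups of $G_u$ are finitely generated.

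\emph{Step 2: The edge groups of $T$ are finitely generated.} Choose $T_1\to T$ by Lemma~\ref{resolution}. Let $e=[v,v']$ be an edge of $T$, and put $A=G_e^+$. If $A$ has bounded orbits in $T_1$, it is finitely generated by Step 1. If it contains a hyperbolic element, it preserves the axis of that element, and is a cyclic extension of a subgroup of an edge group of $T_1$. It is then finitely generated as well.

In the remaining case, $A$ has unbounded orbits and there is a ray $f_1,f_2,\dots$ of edges in $T_1$ such that every element of $A$ fixes a subray. The groups $A_i=A\cap G_{f_i}$ increase to $A$, and the edges $f_i$ lie in distinct $A$-orbits. The edges of $T_1$ over $e$ form finitely many $A$-orbits. So for large $i$ the edge $f_i$ does not map to $e$. Every element of $A$ therefore fixes an edge of $T$ other than $e$, and so lies in $K_v\cup K_{v'}$. A group is not a union of two proper subgroups, so we may assume that $A=K_v$.

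For large $i$ the edge $f_i$ now maps into the star of $v$. The edges over this star form finitely many $G_v$-orbits. If $g\in G_v$ takes $f_i$ to $f_j$, then $A_j=gA_ig^{-1}=A_i$, by Definition~\ref{admissible}(4). So the chain $(A_i)$ stabilizes and $A$ fixes an edge of $T_1$, a contradiction.

Thus Step 1 applies to $T$ itself.

\emph{Step 3: Rigid vertices are Kleinian.} Let $v$ be rigid. By Step 1 it suffices to show that $G_v^+$ is nonabelian. If $T$ is a point, this holds because $G^2$ is nonabelian. Otherwise, for each edge $e$ at $v$, a nontrivial element of $G_e^+$ fixes no other edge at $v$. If $G_v^+$ were abelian, it would therefore fix every edge at $v$, contradicting $K_v=1$.

\emph{Step 4: Fibred vertices are planar.} If $T$ is a point, this follows from (A5) and the special case of (A6). Otherwise we show that the groups $K_v$ form a certificate. Conditions (1) and (2) of Definition~\ref{certificate} follow from admissibility.

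At a rigid vertex, the groups $G_e^+$ are distinct maximal parabolic subgroups of the finitely generated torsion-free Kleinian group $G_v^+$, as in the proof of Proposition~\ref{gluing}. By the relative compact core theorem and Thurston's hyperbolization of pared manifolds \cite{Kap}, this group has a geometrically finite representation with the same parabolic subgroups. So it is hyperbolic relative to them, which gives (4).

Let $v$ be fibred, so that $G_v$ is virtually $F$ or $F\times\Z$. If $K_v\ne1$, it is an infinite abelian normal subgroup, and $G_v/K_v$ is virtually free. Suppose that $K_v=1$. An element central in a finite index subgroup of $G_v^+$ commutes with a nontrivial element of each incident $G_e^+$. It therefore fixes every edge at $v$, and is trivial. So $G_v$ is virtually free in this case too, and (3) holds. The nontrivial groups $G_e^+/K_v$ are infinite cyclic and form a malnormal family in $G_v^+/K_v$. This gives (4), by \cite[Theorem 7.11]{Bow}.

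The inclusion of $T$ in the model is nondegenerate and preserves labels. By (A6), every fibred vertex is planar. Proposition~\ref{gluing} completes the proof.
\end{proof}

\subsection{The algorithm}\label{algorithm}
One can decide whether a one-ended group $G$ is exceptional by applying (Q3) to $G^2$ and to $G^2\times\Z$. By Stallings' fibration theorem, the second is the group of a closed geometric 3-manifold exactly when $G^2$ is a closed surface group.

\begin{algorithm}[ht]
\caption{Decide if a one-ended group is a 3-manifold group.}\label{alg1}
\begin{algorithmic}[1]
\Procedure{OneEndedManifold?}{$G$}
\State In parallel, run \Call{FindManifold}{$G$} and \textbf{return} \texttt{Yes} if it halts
\If{$G$ is not exceptional and $G^2$ is abelian}
\State \Return \texttt{No}
\EndIf
\For{each $w\colon G\to\{\pm1\}$}
\State Run the next two searches in parallel until one succeeds:
\State \quad search for a witness that $w$ is not tame;
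\State \quad if $G$ is not exceptional, run \textsc{Bound}, then seek a contradiction in $\Th(G,w)$
\EndFor
\State \Return \texttt{No}
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{proposition}\label{correct1}
Algorithm~\ref{alg1} is correct.
\end{proposition}

\begin{proof}
Suppose that $G$ is a 3-manifold group. If $G^2$ is abelian, it is $\Z^2$ or $\Z^3$, so $G$ is exceptional and the first \texttt{No} is not reached. The orientation character is tame, and in the non-exceptional case its theory is consistent. So the loop never finishes, and the algorithm returns \texttt{Yes}.

Suppose that $G$ is not a 3-manifold group, and consider a character $w$. If $w$ is not tame, the first search succeeds. If $w$ is tame, then $G$ is not exceptional, by Lemma~\ref{exceptional}. The procedure \textsc{Bound} halts, and $\Th(G,w)$ has no model by Theorem~\ref{consistent}. The second search succeeds by (Q1). So the algorithm returns \texttt{No}.
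\end{proof}

\section{Deciding the problem in general}\label{general}

It remains to cut along spheres, discs and projective planes. To apply Touikan's algorithm we first need to remove torsion.

\begin{lemma}\label{torsionfree}
From a finite presentation of $G$ one can compute a finite index normal subgroup $G_*$ that is torsion-free whenever $G$ is a 3-manifold group.
\end{lemma}

\begin{proof}
Let $G^2$ have $r$ generators. If $G$ is a 3-manifold group, then $G^2$ is the group of an orientable 3-manifold. It is therefore the free product of a torsion-free group and at most $r$ finite subgroups $\Gamma_i$ of $\mathrm{SO}(4)$. By Jordan's theorem each $\Gamma_i$ has an abelian subgroup $A_i$ of index at most a universal constant $J$. The preimage of $A_i$ under the retraction $G^2\to\Gamma_i$ has index at most $J$, and $A_i$ is a direct summand of its first homology.

Let $t$ be the largest order of the torsion in the first homology of a subgroup of index at most $J$ in $G^2$. Then $|\Gamma_i|\le Jt$. The kernel of $G^2\to\prod\Gamma_i$ is torsion-free. So we may take $G_*$ to be the intersection of all subgroups of index at most $(Jt)^r$ in $G^2$.
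\end{proof}

Suppose that $G_*$ is torsion-free. For a finitely presented subgroup $H\le G$, the word problem and (Q3) decide whether $H\cap G_*$ is trivial, infinite cyclic, or a nontrivial free product. By Stallings' theorem on ends, we can thus decide whether $H$ is finite, is one-ended, or splits over a finite group. In the last case a search finds a splitting.

Apply this to $G$, and then repeatedly to the vertex groups. Each step replaces $H\cap G_*$ by proper free factors, so the process stops by Grushko's theorem. Assemble the splittings into one graph of groups. Make it \emph{reduced} by collapsing non-loop edges whose group equals an adjacent vertex group. Delete the edges with trivial group, and call the fundamental groups of the remaining components the \emph{factors} of $G$. They are freely indecomposable, and $G$ is their free product with a free group. Taking covers and connected sums shows that $G$ is a 3-manifold group exactly when every factor is.

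\begin{lemma}\label{factor}
A factor $H$ is a 3-manifold group if and only if one of the following holds.
\begin{enumerate}
\item $H$ is finite and has a free orthogonal action on $S^3$.
\item $H\cong\Z\times\Z/2$.
\item Every vertex group of $H$ is a one-ended 3-manifold group, every edge group has order two, and no involution fixes two edges of the Bass--Serre tree.
\end{enumerate}
These conditions are decidable.
\end{lemma}

\begin{proof}
The first two kinds of group are realized by spherical manifolds and by $\R P^2\times S^1$. In case (3), the half-edges at each vertex determine distinct conjugacy classes of involutions. By Proposition~\ref{characteristic} these correspond to distinct boundary projective planes of a manifold realizing the vertex group. Gluing along them realizes $H$.

Conversely, let $H=\pi_1N$, with $N$ compact and without boundary spheres. If $H$ is finite, then (1) holds by geometrization. Otherwise $H$ is freely indecomposable and not $\Z$, so $N$ is irreducible with incompressible boundary. Cut $N$ along a maximal family of disjoint two-sided projective planes, none parallel to another or to the boundary \cite{Eps}. No piece has a group that splits over a finite subgroup, since such a splitting would produce an essential sphere, disc or projective plane. A piece with finite group is $\R P^2\times I$, by \cite{Eps,Liv} and the Poincar\'e conjecture. In that case $N=\R P^2\times S^1$, and (2) holds.

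In the remaining case all pieces have one-ended groups. By Proposition~\ref{characteristic}, finite subgroups of $H$ have order at most two, and each involution lies in at most two maximal one-ended subgroups. Now consider the splitting that we computed. A finite vertex group would equal all its incident edge groups. As the splitting is reduced, it would be the only vertex group, and $H$ would be virtually free. So the vertex stabilizers are exactly the maximal one-ended subgroups, and (3) follows.

Condition (1) is decidable by (Q2), and (2) can be read from the reduced splitting. For (3), apply Algorithm~\ref{alg1} to the vertex groups. Then search for conjugators that identify each edge involution with a boundary projective plane, and check that the planes found are distinct.
\end{proof}

\begin{algorithm}[ht]
\caption{Decide if a group is a 3-manifold group.}\label{alg2}
\begin{algorithmic}[1]
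\Procedure{Manifold?}{$G$}
\State Compute $G_*$, and run the next three lines in parallel:
\State \quad if \Call{FindManifold}{$G$} halts, \textbf{return} \texttt{Yes} with its output;
\State \quad if a nontrivial element of finite order is found in $G_*$, \textbf{return} \texttt{No};
\State \quad compute the factors of $G$, and if one fails Lemma~\ref{factor}, \textbf{return} \texttt{No}
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{theorem}
Algorithm~\ref{alg2} is correct.
\end{theorem}

\begin{proof}
If $G$ is a 3-manifold group, then $G_*$ is torsion-free. The factors are computed correctly, and all of them satisfy Lemma~\ref{factor}. So only the first search returns an answer.

If $G$ is not a 3-manifold group, the first search never halts. If $G_*$ has torsion, the second search finds it. Otherwise the third computes the factors, and one of them fails.
\end{proof}

This proves Theorem~\ref{main}.

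\begin{proof}[Proof of Theorem~\ref{closed}]
We may assume that Algorithm~\ref{alg2} returns \texttt{Yes}. By Kneser's conjecture \cite[Theorem 7.1]{Hem}, $G$ is the group of a closed, or closed orientable, 3-manifold exactly when every factor is. Finite factors are realized by closed orientable manifolds. The group $\Z\times\Z/2$ is realized by a closed manifold and by no orientable one.

For a factor $H$ of type (3), find a compact realization $N$ without boundary spheres. By the proof of Lemma~\ref{factor}, $N$ is closed exactly when every maximal one-ended subgroup has virtual cohomological dimension three and every involution lies in two of them. It is closed and orientable exactly when $H$ is torsion-free and $H_3(H;\Z)\ne0$. Both conditions depend only on $H$. So it suffices to inspect the triangulation of $N$.
\end{proof}

\section{Illustrative examples}\label{examples}

\begin{example}
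Consider the automorphism $a\mapsto ab^5$, $b\mapsto b$, which is also examined in \cite{BQW}. Its mapping torus is
\[G=\langle a,b,t\mid tat^{-1}=ab^5,\ tbt^{-1}=b\rangle.\]
Put $c=aba^{-1}$. Then $G$ is an HNN extension of $V=\langle b,c\rangle\times\langle t\rangle$, with $a^{-1}ca=b$ and $a^{-1}ta=b^5t$. Take $w$ trivial, and label all vertices of the Bass--Serre tree fibred. The group $K_v$ is $\langle t\rangle$, and at a neighbouring vertex it is $\langle b^5t\rangle$. These meet trivially, and the tree is admissible. The vertex is planar: $O$ is a pair of pants, and $a_1,a_2$ are the boundary circles representing $b$ and $c$. Proposition~\ref{gluing} glues two boundary tori of $O\times S^1$ together, and recovers the mapping torus of the fifth power of a Dehn twist.
\end{example}

\begin{example}
Let $P$ be a pair of pants. Form a closed orientable manifold $M$ by attaching one-cusped hyperbolic manifolds to the three boundary tori of $P\times S^1$. Let $h$ be the circle fibre, and put
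\[G=\pi_1M*_{h=[x,y]}F(x,y).\]
The evident splitting is admissible for the trivial character. Its three rigid vertices are Kleinian, and the vertex carrying $F(x,y)$ is planar. The vertex carrying $\pi_1(P\times S^1)$ is not planar. The three torus edges occupy all of $\partial P$, and leave no arc for the cyclic edge. Axiom (A6) therefore forbids this tree. Indeed $G$ is not a 3-manifold group, since it is torsion-free and one-ended and contains a closed aspherical 3-manifold group with infinite index.
\end{example}

\end{document}
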